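\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}[rem]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mes}{\mathrm{mes}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Almost equilateral sets and ultrametrics in arbitrary normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $n$-dimensional normed space contains
$\exp(n^{1/2-o(1)})$ points whose mutual distances agree up to a factor
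$1+\eps$. More generally, every ultrametric space on $N$ points embeds with
distortion $1+\eps$ into every normed space of dimension
$(\log N)^{2+o(1)}$. The Alon--Milman theorem \cite{AM} gives this in
dimension $\exp(C(\log\log N)^2)$. For spaces uniformly isomorphic to
$\ell_\infty^n$ we reach the optimal, exponential, number of points. The proof
carries over to arbitrary norms the auxiliary uniformly log-concave measures
that Milman and Sodin \cite{MS} used for uniformly convex bodies.
\end{abstract}

\section{Introduction}

Let $V=(\RR^n,\norm{\cdot})$ be a normed space, and let $(\mathcal M,d)$ be a
finite metric space. We say that $\mathcal M$ embeds into $V$ with distortion
$D$ if there are $f:\mathcal M\to V$ and $s>0$ such that
\[
 s\,d(x,y)\le\norm{f(x)-f(y)}\le D\,s\,d(x,y),\qquad x,y\in\mathcal M .
\]
The space $\mathcal M$ is called ultrametric if
$d(x,z)\le\max(d(x,y),d(y,z))$ for all $x,y,z$. For $\eps>0$, let $q_\eps(V)$
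be the supremum of those $q$ for which every ultrametric space with at most
$e^q$ points embeds into $V$ with distortion $1+\eps$. Two points always
embed, so $q_\eps(V)\ge1$.

\begin{ex}
A space in which all non-zero distances are equal is ultrametric. Hence, for
$q<q_\eps(V)$, there are $\lfloor e^q\rfloor$ points in $V$ with all mutual
distances in $[1,1+\eps]$. Such a set is called $(1+\eps)$-equilateral.
Comparing volumes, we see that $q_\eps(V)\le Cn$ for $\eps\le1$.
\end{ex}

\begin{ex}\label{ex:lp}
For $1\le p\le\infty$ one has $q_\eps(\ell_p^n)\ge c(\eps)n$; see Bartal,
Linial, Mendel and Naor \cite{BLMN04} and Bartal and Mendel \cite{BM04}.
\end{ex}

Our aim is a lower bound on $q_\eps(V)$ that requires no information about
the norm.

\setcounter{subsection}{-1}
\subsection{Assumptions and Notation}

Throughout, $n\ge2$, $K$ is the unit ball of $V$, and $K^\circ$ is the unit
ball of the dual norm $\norm{\cdot}_*$. The Euclidean norm is $|\cdot|$, its
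unit ball is $B$, and $\mes_n$ is the Lebesgue measure. We write $G$ for a
standard Gaussian vector, and $\sigma=(\sigma_i)$ for a vector of independent
uniform signs. If $a$ is a vector and $U$ is a set of coordinates, $a\one_U$
agrees with $a$ on $U$ and vanishes elsewhere. For a finite symmetric set
$\Phi\subset K^\circ$, put
\[
 h_\Phi(x)=\max_{\varphi\in\Phi}\langle\varphi,x\rangle .
\]
The letters $c,C$ stand for positive universal constants that may change from
line to line. Finally,
\[
 A(\eps)=\frac1\eps\log\frac2\eps,\qquad 0<\eps\le1 .
\]

\subsection{Embedding theorems}

Large almost equilateral sets are known to exist in every space once the
distortion exceeds $\sqrt2$. The following statement is a consequence of
\cite{ABV}; an earlier version is due to Bourgain (see
\cite[Section~2.2]{OR}).

\begin{thm*}[Arias-de-Reyna -- Ball -- Villa]
For every $D>\sqrt2$ there is $c(D)>0$ such that every $n$-dimensional normed
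space contains a $D$-equilateral set of at least $\frac14\exp(c(D)n)$ points.
\end{thm*}

Ostrovskii and Randrianantoanina \cite{OR} proved that ultrametric spaces of
exponential size embed into every $V$ with a universal (large) distortion.
They also record, as a long-standing problem, the question whether $\sqrt2$
can be replaced by $1$ in the theorem above. The answer is positive for spaces
with a $1$-subsymmetric basis (Bastero, Bernu\'es and Kalton \cite{BBK}) and
for uniformly convex spaces \cite{ABV}.

For a general norm and distortion close to $1$, the best estimate we know of
comes from a linear result \cite{AM}.

\begin{thm*}[Alon -- Milman]
Every $n$-dimensional normed space has a subspace that is
$(1+\eps)$-isomorphic to $\ell_2^m$ or to $\ell_\infty^m$, where
$m\ge\exp(c(\eps)\sqrt{\log n})$.
\end{thm*}

Together with Example~\ref{ex:lp}, this gives
$q_\eps(V)\ge\exp(c(\eps)\sqrt{\log n})$ for large $n$, which is smaller than
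any power of $n$. That route leads no further, since the Alon--Milman bound
is attained by $\ell_p^n$ with $p$ of order $\sqrt{\log n}$. We prove a power
estimate, with an exponent that does not depend on $\eps$.

\begin{thm}\label{thm:main}
Let $0<\eps\le1$ and $n\ge n_0(\eps)$. Every $n$-dimensional normed space $V$
satisfies
\begin{equation}\label{eq:main}
 q_\eps(V)\ge\frac{\sqrt n}{(\log n)^{CA(\eps)}} .
\end{equation}
In particular, $V$ contains a $(1+\eps)$-equilateral set of
$\exp(n^{1/2-o(1)})$ points.
\end{thm}

\begin{cor}\label{cor:dim}
Let $N\ge N_0(\eps)$. Every ultrametric space on $N$ points embeds with
distortion $1+\eps$ into every normed space of dimension at least
\[
 (\log N)^2(\log\log N)^{CA(\eps)} .
\]
\end{cor}

\begin{rem}
Theorem~\ref{thm:main} falls short of the exponential size asked for in the
problem above, and so does not answer that problem as posed. It gives the
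requested embeddings in dimension $(\log N)^{2+o(1)}$ instead of
$C(\eps)\log N$. We do not claim that the exponent $1/2$ is optimal.
\end{rem}

\subsection{Uniformly log-concave measures}

A probability measure $\mu$ with density $\exp(-g)$, where
$g:\RR^n\to\RR\cup\{+\infty\}$, is uniformly log-concave in the sense of
Milman and Sodin \cite{MS} if
\begin{equation}\label{eq:ulc}
 \frac{g(x)+g(y)}2-g\Big(\frac{x+y}2\Big)\ge\delta(\norm{x-y})
\end{equation}
for a function $\delta$ that is positive on $(0,\infty)$. They proved a
dimension-free isoperimetric inequality for such measures. Following Bobkov
and Ledoux \cite{BoL}, they then attached to a uniformly convex body an
auxiliary measure satisfying (\ref{eq:ulc}), namely a Gaussian-type weight cut
off outside a multiple of the body. This recovers the concentration theorem of
Gromov and Milman \cite{GM}. Concentration of the distance between two
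independent random points, in turn, produces almost equilateral sets.

We need only the Euclidean case of the isoperimetric inequality, which goes
back to \cite{BaL}, and only the following consequence of it.

\begin{thm*}[Bakry -- Ledoux]
Suppose that $\mu$ satisfies (\ref{eq:ulc}) with the Euclidean norm and
$\delta(t)=t^2/8$. If $u$ is $\Lambda$-Lipschitz with respect to $|\cdot|$ and
$m$ is a median of $u$, then
\begin{equation}\label{eq:conc}
 \mu\{|u-m|>s\}\le\exp\big(-s^2/(2\Lambda^2)\big),\qquad s>0 .
\end{equation}
\end{thm*}

A general norm supplies no uniform convexity. We borrow it from a Euclidean
structure, and use the cut-off to suppress the part of the norm that has a
large Euclidean Lipschitz constant. The auxiliary measure is
\begin{equation}\label{eq:mu}
 d\mu(x)=\frac1Z\,e^{-|x|^2/2}\,\one\{x\in K_\tau\}\,dx,\qquad
 K_\tau=\{x\in K\,;\ h_\Phi(x)\le\tau\},
\end{equation}
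where $\Phi$ will be a Euclidean net of $K^\circ$. This measure satisfies
(\ref{eq:conc}). It is useful as long as the normalising factor $Z$ is not too
small, and the next theorem describes what happens otherwise.

\begin{thm}\label{thm:alt}
There is a universal constant $c_0\in(0,1]$ with the following property.
Assume that $\EE\norm{G}_*=n$. Let $\Phi\subset K^\circ$ be finite and
symmetric, let $k\ge1$ be an integer with $(\#\Phi)^k\le e^n$, and let
$0<\tau<1$. Then at least one of the following holds.
\begin{enumerate}
\item The factor $Z$ in (\ref{eq:mu}) satisfies $Z\ge c_0^n\,\mes_n(K)$.
\item There are $k'\ge\tau k/4$ vectors $x_1,\dots,x_{k'}\in V$ such that
\[
 \min_i\norm{x_i}\ge1,\qquad
 \EE\Big\Vert\sum_i\sigma_ix_i\Big\Vert\le\frac{C\log n}{\tau}.
\]
\end{enumerate}
\end{thm}

The proof is a volumetric form of Maurey's empirical method, which Pisier
\cite{P81} applied to subspaces of $\ell_\infty^m$. The first alternative is
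treated in Section~\ref{sec:conc} by concentration.

In the second alternative, the usual step would be to extract an almost
isometric copy of $\ell_\infty^m$ by the blocking argument of James \cite{J}.
Each round of blocking costs a power of the dimension. In
Section~\ref{sec:cube} we avoid this loss by asking only that \emph{most} sign
vectors have almost the same norm. Each round then costs a factor depending on
$\eps$ alone.

\subsection{Application: Special classes of spaces}

Under additional hypotheses, the same arguments give exponential or nearly
exponential sizes.

\subsubsection{Spaces related to $\ell_\infty$}

\begin{thm}\label{thm:cube}
Let $0<\eps\le1$ and $D\ge1$.
\begin{enumerate}
\item If $V$ is $D$-isomorphic to $\ell_\infty^n$, then
$q_\eps(V)\ge n\,(2D)^{-CA(\eps)}$.
\item If $V$ is $D$-isomorphic to a subspace of $\ell_\infty^m$ and
$n\ge n_0(\eps,D)$, then
\[
 q_\eps(V)\ge\frac{n}{\log(2m)\,(\log n)^{CA(\eps)}} .
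\]
\end{enumerate}
\end{thm}

Part 1 answers the problem recorded in \cite{OR} positively for spaces
uniformly isomorphic to $\ell_\infty^n$, and does so for all ultrametrics. For
these spaces James's argument yields $q_\eps(V)\ge n^{c\eps/\log(2D)}$ when
$n$ is large.

\subsubsection{Spaces of finite cotype}

We say that $V$ has cotype $p<\infty$ with constant $\kappa$ if
$(\sum\norm{x_i}^p)^{1/p}\le\kappa\,\EE\norm{\sum\sigma_ix_i}$ for every
finite sequence in $V$.

\begin{cor}\label{cor:cotype}
If $V$ has cotype $p$ with constant $\kappa$ and $n\ge n_0(\eps,p,\kappa)$,
then $q_\eps(V)\ge n/(\log n)^{p+4}$.
\end{cor}

\subsection{Connection to the nonlinear Dvoretzky theorem}

Bartal, Linial, Mendel and Naor \cite{BLMN05} proved that, for $D>2$, every
metric space on $N$ points has a subset of at least $N^{c(D)}$ points that is
$D$-bi-Lipschitz equivalent to an ultrametric space. They also showed that,
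for $D<2$, the largest subset that embeds into Hilbert space with distortion
$D$ may have logarithmic size. Corollary~\ref{cor:dim} allows an arbitrary
target of polylogarithmic dimension, with the same threshold.

\begin{cor}\label{cor:ramsey}
Let $D>2$ and $N\ge N_0(D)$. Every metric space on $N$ points has a subset of
at least $N^{c(D)}$ points that embeds with distortion $D$ into every normed
space of dimension at least $(\log N)^2(\log\log N)^{C(D)}$.
\end{cor}

Theorems~\ref{thm:alt} and~\ref{thm:main} are proved in
Section~\ref{sec:general}, and the remaining statements in
Section~\ref{sec:apps}.

\section{A Concentration Argument}\label{sec:conc}

From now on we assume that $0<\eps\le c_0/100$, and write $\theta=1-\eps$. We
shall obtain embeddings with distortion $1+C\eps$. This suffices, because
dividing $\eps$ by a universal constant multiplies $A(\eps)$ by at most a
universal constant.

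\subsection{Reduction to one pair of points}

We use the familiar random embedding of a tree, in which an independent vector
is attached to each vertex (cf.\ \cite{BLMN04,OR}). Let $\nu_0,\nu_1,\dots$ be
probability measures on $V$, all supported in one bounded set. Let $X_j,X_j'$
($j\ge0$) be independent, with $X_j$ and $X_j'$ distributed according to
$\nu_j$. Set
\begin{equation}\label{eq:Y}
 Y_\ell=\sum_{j\ge0}\theta^j\,(X_{\ell+j}-X'_{\ell+j}),\qquad\ell\ge0 .
\end{equation}

\begin{lem}\label{lem:pair}
Suppose that $0<a\le b$ and that
\[
 \PP\{a\le\norm{Y_\ell}\le b\}\ge1-e^{-2q}\quad\text{for all }\ell\ge0 .
\]
Then every ultrametric space with at most $e^q$ points embeds into $V$ with
distortion $b/(a\theta)$.
\end{lem}

\begin{proof}
Rescale the space so that its diameter is at most $1$. For $j\ge0$, the
relation $d(x,y)\le\theta^{j+1}$ is an equivalence relation; let $P_j(x)$ be
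the class of $x$. For each $j$ and each class $P$ at level $j$, draw a vector
$X_{j,P}$ from $\nu_j$, all independently. Define
\[
 f(x)=\sum_{j\ge0}\theta^jX_{j,P_j(x)} .
\]
Let $x\ne y$, and choose $\ell\ge0$ with
$\theta^{\ell+1}<d(x,y)\le\theta^\ell$. Then $P_j(x)\ne P_j(y)$ exactly when
$j\ge\ell$, so $f(x)-f(y)$ is distributed as $\theta^\ell Y_\ell$. Thus
\[
 a\,d(x,y)\le\norm{f(x)-f(y)}\le(b/\theta)\,d(x,y)
\]
outside an event of probability at most $e^{-2q}$. There are fewer than
$e^{2q}$ pairs, and the union bound completes the proof.
\end{proof}

\subsection{The auxiliary measure}

\begin{prop}\label{prop:conc}
Let $\Phi\subset K^\circ$ be a finite symmetric set with
$K^\circ\subset\Phi+rB$, and let $\tau=\eps^2$. If the factor $Z$ in
(\ref{eq:mu}) satisfies $Z\ge c_0^n\,\mes_n(K)$, then
\[
 q_{C\eps}(V)\ge\frac{\eps^3}{8r^2}.
\]
\end{prop}

\begin{proof}
For every $\varphi\in K^\circ$ choose $\pi(\varphi)\in\Phi$ with
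$|\varphi-\pi(\varphi)|\le r$, and put
\[
 u(x)=\sup_{\varphi\in K^\circ}\langle\varphi-\pi(\varphi),x\rangle .
\]
The function $u$ is $r$-Lipschitz with respect to $|\cdot|$, and
\begin{equation}\label{eq:approx}
 \big|\norm{x}-u(x)\big|\le h_\Phi(x),\qquad x\in\RR^n .
\end{equation}

Take $\nu_j=\mu$ for all $j$. The vectors $Y_\ell$ then have a common law, so
we consider only $Y=Y_0$. Choose $J$ with $2\theta^J\le\eps^2$, and let
$\widetilde Y$ be the sum of the terms with $j<J$ in (\ref{eq:Y}). Since $\mu$
is supported in $K_\tau$,
\[
 \Vert Y-\widetilde Y\Vert\le\frac{2\theta^J}{\eps}\le\eps,\qquad
 h_\Phi(\widetilde Y)\le\frac{2\tau}\eps=2\eps .
\]
By (\ref{eq:approx}), we conclude that
\begin{equation}\label{eq:3eps}
 \big|\norm{Y}-u(\widetilde Y)\big|\le3\eps\quad\text{almost surely.}
\end{equation}

The joint law of $(X_j,X_j')_{j<J}$ is the standard Gaussian measure on
$\RR^{2Jn}$ conditioned on a convex set, so it satisfies (\ref{eq:conc}). As a
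function of these vectors, $u(\widetilde Y)$ has Lipschitz constant at most
$r(2\sum_j\theta^{2j})^{1/2}\le r\sqrt{2/\eps}$. Let $m$ be a median of
$u(\widetilde Y)$. From (\ref{eq:conc}) with $s=\eps$ and (\ref{eq:3eps}),
\begin{equation}\label{eq:window}
 \PP\{m-4\eps\le\norm Y\le m+4\eps\}\ge1-\exp\big(-\eps^3/(4r^2)\big).
\end{equation}

It remains to bound $m$ from below. The density of $\mu$ is at most $1/Z$.
Conditioning on all the vectors except $X_0$, we get
\[
 \PP\{\norm Y\le c_0/3\}\le\frac{(c_0/3)^n\,\mes_n(K)}{Z}\le3^{-n}<\frac12 .
\]
Hence the events $\{\norm Y>c_0/3\}$ and $\{u(\widetilde Y)\le m\}$ occur
together with positive probability, and (\ref{eq:3eps}) gives
$m\ge c_0/3-3\eps$. Therefore $m-4\eps\ge c_0/6$, and the ratio of the two
bounds in (\ref{eq:window}) is at most $1+48\eps/c_0$. Now apply
Lemma~\ref{lem:pair}.
\end{proof}

\section{Vectors with a Small Rademacher Average}\label{sec:cube}

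\subsection{Norms close to the maximum norm}

We first consider a norm that is equivalent to $\norm{\cdot}_\infty$, up to an
error term that is small on most sign vectors.

\begin{prop}\label{prop:cube}
Let $x_1,\dots,x_k\in V$ satisfy $\norm{x_i}\ge1$, and let $D\ge1$. Suppose
that $N_1,N_2$ are seminorms on $\RR^k$ such that, for all $a\in\RR^k$,
\begin{equation}\label{eq:split}
\begin{gathered}
 \Big|\,\Big\Vert\sum_ia_ix_i\Big\Vert-N_1(a)\Big|\le N_2(a),\\
 N_1(a)\le D\norm a_\infty,\qquad \EE N_2(\sigma)\le\eps^2 .
\end{gathered}
\end{equation}
Then $q_{20\eps}(V)\ge k\,(2D)^{-CA(\eps)}$.
\end{prop}

The proof combines the triangle inequality trick of James \cite{J} with the
Sauer--Shelah lemma \cite{Sa,Sh}, which is also an ingredient of \cite{AM}. A
family $\mathcal B\subset\{-1,1\}^S$ \emph{shatters} $U\subset S$ if every
element of $\{-1,1\}^U$ is the restriction of an element of $\mathcal B$. The
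lemma says that if $\mathcal B$ shatters no set with more than $s$ elements,
then $\#\mathcal B\le\sum_{i\le s}\binom{\#S}{i}$.

\begin{proof}[Proof of Proposition~\ref{prop:cube}]
Let $M=\lceil\eps^{-2}\rceil$, so that $\theta^M\le\eps$. Put
\[
 q=\frac{k}{192M}\,(2D)^{-\eps^{-1}\log(16M)} .
\]
Since $2D\ge2$, we have $q\ge k(2D)^{-CA(\eps)}$. We show that
$q_{20\eps}(V)\ge q$, and we may assume that $q\ge1$.

\medskip
\noindent{\bf Step 1}: Choice of a stable set of coordinates.
\medskip

For $U\subset\{1,\dots,k\}$ define
\[
 F(U)=\max\{N_1(a)\,;\ a\text{ is supported in }U,\ \norm a_\infty\le1\}.
\]
By convexity, the maximum is attained at a sign vector on $U$. Jensen's
inequality gives
\begin{equation}\label{eq:jensen}
 \EE N_2(\sigma\one_U)\le\EE N_2(\sigma)\le\eps^2 .
\end{equation}
In particular $N_1(e_i)\ge1-\eps^2$ for each coordinate vector $e_i$. So
$1/2\le F(U)\le D$ whenever $U\ne\emptyset$.

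Start from $I=\{1,\dots,k\}$. As long as there is $U\subset I$ with
$\#U\ge\#I/(16M)$ and $F(U)<(1-\eps)F(I)$, replace $I$ by $U$. This stops
after at most $\eps^{-1}\log(2D)$ rounds. The final set $I$ satisfies
$\#I\ge192Mq$. Writing $t=F(I)\ge1/2$, we have
\begin{equation}\label{eq:stable}
 F(U)\ge(1-\eps)t\quad\text{for all }U\subset I\text{ with }
 \#U\ge\frac{\#I}{16M}.
\end{equation}
Let $m=\lfloor\#I/M\rfloor$, and note that $m\ge\#I/(2M)$ and $m\ge192q-1$.
Fix disjoint sets $I_0,\dots,I_{M-1}\subset I$ with $m$ elements each. For
$j\ge M$, let $I_j=I_{j\bmod M}$.

\medskip
\noindent{\bf Step 2}: Most differences have a large piece.
\medskip

Fix $j$. Call a vector $v\in\{-1,0,1\}^k$ supported in $I_j$ \emph{good} if
$N_1(v\one_U)\ge(1-\eps)t$ for some subset $U$ of its support, and \emph{bad}
otherwise. Let $\sigma,\sigma'$ be independent uniform sign vectors on $I_j$,
and let $v=(\sigma-\sigma')/2$. We claim that
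\begin{equation}\label{eq:bad}
 \PP\{v\text{ is bad}\}\le e^{-m/32}.
\end{equation}

The support $S$ of $v$ is a uniformly random subset of $I_j$. Given $S$, the
vector $v$ is uniform in $\{-1,1\}^S$. Let $\mathcal B_S$ be the family of bad
vectors with support $S$. If $\mathcal B_S$ shatters $U$, then every sign
vector $a$ on $U$ has $N_1(a)<(1-\eps)t$, so $F(U)<(1-\eps)t$. By
(\ref{eq:stable}), this forces $\#U<\#I/(16M)\le m/8$. The Sauer--Shelah lemma
and Hoeffding's inequality now give
\[
 \PP\{v\text{ is bad}\}\le\EE\;2^{-\#S}\sum_{i\le m/8}\binom{\#S}{i}
 =\PP\{\mathrm{Bin}(m,1/4)\le m/8\}\le e^{-m/32}.
\]

\medskip
\noindent{\bf Step 3}: The embedding.
\medskip

Let $\nu_j$ be the law of $\frac12\sum_{i\in I_j}\sigma_ix_i$, conditioned on
the event $N_2(\sigma\one_{I_j})\le2\eps^2$. By (\ref{eq:jensen}) and Markov's
inequality, this event has probability at least $1/2$. Fix $\ell\ge0$. We can
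write $Y_\ell=\sum_iz_ix_i$, where
\[
 z=\sum_{j\ge0}\theta^jv_j,
\]
and $v_j\in\{-1,0,1\}^k$ is half the difference of two independent conditioned
sign vectors on $I_{\ell+j}$.

We have $N_2(v_j)\le2\eps^2$, and hence $N_2(z)\le2\eps\le4\eps t$. A given
coordinate belongs to $I_{\ell+j}$ for at most one residue of $j$ modulo $M$,
and $\theta^M\le\eps$. Therefore
\begin{equation}\label{eq:z}
 \norm z_\infty\le1+2\eps,\qquad
 \norm{(z-v_0)\one_{I_\ell}}_\infty\le2\eps .
\end{equation}
As $z$ is supported in $I$, it follows that $N_1(z)\le(1+2\eps)t$.

Suppose that $v_0$ is good, and let $U$ be as in the definition. The vector
$w=2v_0\one_U-z$ is supported in $I$, and (\ref{eq:z}) shows that
$\norm w_\infty\le1+2\eps$. Hence
\[
 N_1(z)\ge2N_1(v_0\one_U)-N_1(w)\ge2(1-\eps)t-(1+2\eps)t=(1-4\eps)t .
\]
By (\ref{eq:split}), we obtain
\[
 (1-8\eps)t\le\norm{Y_\ell}\le(1+6\eps)t
\]
whenever $v_0$ is good. The two conditionings multiply the bound
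(\ref{eq:bad}) by at most $4$, and
$4e^{-m/32}\le4e^{1/32-6q}\le e^{-2q}$ because $q\ge1$. Lemma~\ref{lem:pair}
gives embeddings with distortion
$(1+6\eps)/((1-8\eps)(1-\eps))\le1+20\eps$.
\end{proof}

\subsection{Splitting the norm}

Next we show that a bound on the Rademacher average implies (\ref{eq:split})
on a large set of coordinates. Splitting a set of functionals into an $\ell_1$
part and a remainder is the idea behind Talagrand's Bernoulli conjecture,
proved by Bednorz and Lata{\l}a \cite{BeL}. We can afford logarithmic losses,
so elementary chaining is enough.

We use Sudakov's inequality \cite[Section~3.3]{LT} in the following form. A
compact set $T\subset\RR^k$ with $\EE\sup_{y\in T}\langle y,G\rangle\le W$
contains a Euclidean $r$-net of cardinality at most $\exp(CW^2/r^2)$.

\begin{lem}\label{lem:split}
Let $k\ge2$, and let $x_1,\dots,x_k\in V$ satisfy $\norm{x_i}\ge1$ and
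$\EE\norm{\sum\sigma_ix_i}\le L$. Put $D=C\eps^{-4}L^2\log^3k$, where $C$ is a
sufficiently large universal constant, and assume that $k\ge D$. Then there is
a set $I\subset\{1,\dots,k\}$ with $\#I\ge k/D$ such that the vectors
$(x_i)_{i\in I}$ satisfy (\ref{eq:split}) for some seminorms $N_1,N_2$ on
$\RR^I$.
\end{lem}

\begin{proof}
Let $T=\{(\langle\varphi,x_i\rangle)_{i\le k}\,;\ \varphi\in K^\circ\}$. This
is a symmetric set, and $\norm{\sum a_ix_i}=\sup_{y\in T}|\langle y,a\rangle|$.
By the contraction principle,
\[
 \EE\sup_{y\in T}\langle y,G\rangle\le L\,\EE\max_{i\le k}|G_i|
 \le W:=CL\sqrt{\log k}.
\]
In particular, $|y|\le2W$ on $T$. Let $J=\lceil\log_2\sqrt k\rceil$ and
$T_0=\{0\}$. For $1\le j\le J$, let $T_j$ be a $2^{1-j}W$-net of $T$ with at
most $\exp(C4^j)$ points. Let $\pi_j(y)$ be a point of $T_j$ nearest to $y$,
and put $\Delta_j(y)=\pi_j(y)-\pi_{j-1}(y)$. Then $\Delta_j$ takes at most
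$\exp(C4^j)$ values, and
\[
 |\Delta_j(y)|\le6W2^{-j},\qquad
 \norm{y-\pi_J(y)}_1\le\sqrt k\,2^{1-J}W\le2W .
\]

Let $0<p\le1$, to be chosen below, and put $s_j=W\sqrt p\,4^{-j}$. Write
$\Delta_j=\Delta_j'+\Delta_j''$, where $\Delta_j'$ keeps the coordinates of
modulus greater than $s_j$. Then
$\Vert\Delta_j'(y)\Vert_1\le|\Delta_j(y)|^2/s_j\le36W/\sqrt p$. Set
\[
 y''=\sum_{j=1}^J\Delta_j''(y),\qquad y'=y-y'',
\]
\[
 N_1(a)=\sup_{y\in T}|\langle y',a\rangle|,\qquad
 N_2(a)=\sup_{y\in T}|\langle y'',a\rangle| .
\]
The first inequality in (\ref{eq:split}) is immediate. Since
$y'=y-\pi_J(y)+\sum_j\Delta_j'(y)$, we also have
\begin{equation}\label{eq:N1}
 N_1(a)\le\frac{38JW}{\sqrt p}\,\norm a_\infty .
\end{equation}

Let $I$ contain each index independently with probability $p$, independently
of $\sigma$. If $\mathcal U$ is a finite set of vectors with $|u|\le b$ and
$\norm u_\infty\le s$, Bernstein's inequality yields
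\[
 \EE\max_{u\in\mathcal U}|\langle u,\sigma\one_I\rangle|
 \le C\Big(b\sqrt{p\log(2\,\#\mathcal U)}+s\log(2\,\#\mathcal U)\Big).
\]
For the set of values of $\Delta_j''$, the right-hand side is at most
$CW\sqrt p$. Summing over $j$ gives
\[
 \EE N_2(\sigma\one_I)\le CJW\sqrt p .
\]

Choose $p$ so that the last expression equals $\eps^2/4$. Note that
$(JW)^2\le CL^2\log^3k$. Thus, if the constant in the definition of $D$ is
large enough, then $p\ge8/D$ and the factor in (\ref{eq:N1}) is at most $D$.
By Markov's inequality, $\EE_\sigma N_2(\sigma\one_I)\le\eps^2$ with
probability at least $3/4$. Since $pk\ge8$, Chebyshev's inequality gives
$\#I\ge pk/2\ge k/D$ with probability at least $1/2$. Take a set $I$ with both
properties, and restrict $N_1$ and $N_2$ to $\RR^I$.
\end{proof}

Combining the last two results, we obtain the statement used below.

\begin{cor}\label{cor:rad}
Let $\beta\ge1$, $n\ge n_0(\eps,\beta)$ and $k\le n$. Suppose that
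$x_1,\dots,x_k\in V$ satisfy $\norm{x_i}\ge1$ and
$\EE\norm{\sum\sigma_ix_i}\le\beta\log n$. Then
\[
 q_{20\eps}(V)\ge k\,(\log n)^{-CA(\eps)} .
\]
\end{cor}

\begin{proof}
If $k\le\log^6n$, the claim follows from $q_{20\eps}(V)\ge1$. Otherwise, for
large $n$ the number $D$ in Lemma~\ref{lem:split} is at most $\log^6n<k$. That
lemma and Proposition~\ref{prop:cube} give
$q_{20\eps}(V)\ge(k/D)(2D)^{-CA(\eps)}$.
\end{proof}

\section{General Normed Spaces}\label{sec:general}

\subsection{Additional Preliminaries}

We need three classical facts, all of which can be found in \cite{P89}. The
first is Pisier's estimate for the Rademacher projection.

\begin{thm*}[Pisier]
Let $z:\{-1,1\}^k\to K$, and put $\hat z_i=\EE\,\sigma_iz(\sigma)$. Then
\begin{equation}\label{eq:Kconv}
 \EE\Big\Vert\sum_i\sigma_i\hat z_i\Big\Vert\le C\log n .
\end{equation}
\end{thm*}

The second fact provides the Euclidean structure.

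\begin{thm*}[Figiel -- Tomczak-Jaegermann, Lewis, Pisier]
After a linear change of coordinates,
\begin{equation}\label{eq:position}
 \EE\norm G_*=n\qquad\text{and}\qquad\EE\norm G\le C\log n .
\end{equation}
\end{thm*}

The third combines the Santal\'o inequality with its reverse form \cite{BM87}.

\begin{thm*}[Santal\'o, Bourgain -- Milman]
For any two symmetric convex bodies $K,Q\subset\RR^n$,
\begin{equation}\label{eq:BM}
 \mes_n(Q)\,\mes_n(Q^\circ)\ge c^n\,\mes_n(K)\,\mes_n(K^\circ).
\end{equation}
\end{thm*}

\subsection{Proof of Theorem~\ref{thm:alt}}

We distinguish two cases.

\medskip
\noindent{\bf Case 1}: $\EE\norm{\sum_{i\le k}\sigma_i\varphi_i}_*\le\tau k/2$
for all $\varphi_1,\dots,\varphi_k\in\Phi$.
\medskip

Let $\Psi$ be the set of averages of $k$ elements of $\Phi$, with repetitions
allowed. Then $\#\Psi\le e^n$. Given $\varphi\in\conv\,\Phi$, let
$\xi_1,\dots,\xi_k$ be independent copies of a random element of $\Phi$ with
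mean $\varphi$. By symmetrisation,
\[
 \EE\Big\Vert\varphi-\frac1k\sum_i\xi_i\Big\Vert_*
 \le\frac2k\,\EE\Big\Vert\sum_i\sigma_i\xi_i\Big\Vert_*\le\tau .
\]
Thus $\conv\,\Phi\subset\Psi+\tau K^\circ$. The polar of $K_\tau$ therefore
satisfies
\[
 K_\tau^\circ=\conv\big(K^\circ\cup\tau^{-1}\Phi\big)
 \subset K^\circ+\tau^{-1}\conv\,\Phi\subset\tau^{-1}\Psi+2K^\circ .
\]
Hence $\mes_n(K_\tau^\circ)\le(2e)^n\mes_n(K^\circ)$, and (\ref{eq:BM}) gives
\[
 \mes_n(K_\tau)\ge c^n\,\mes_n(K).
\]

Since $\EE\sup_{x\in K}\langle x,G\rangle=n$, Sudakov's inequality shows that
$K$ is covered by at most $e^{Cn}$ translates of $\sqrt nB$. Both $K_\tau$ and
$B$ are convex and symmetric. By the Brunn--Minkowski inequality, the volume
of $K_\tau\cap(y+\sqrt nB)$ is therefore largest at $y=0$. Consequently,
\[
 Z\ge e^{-n/2}\,\mes_n(K_\tau\cap\sqrt nB)
 \ge e^{-n/2-Cn}\,\mes_n(K_\tau)\ge c_0^n\,\mes_n(K).
\]
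This is the first alternative.

\medskip
\noindent{\bf Case 2}: $\EE\norm{\sum_{i\le k}\sigma_i\varphi_i}_*>\tau k/2$
for some $\varphi_1,\dots,\varphi_k\in\Phi$.
\medskip

For each $\sigma$, choose a point $z(\sigma)\in K$ at which the functional
$\sum\sigma_i\varphi_i$ attains its norm. Then $\norm{\hat z_i}\le1$, and
\[
 \sum_i\norm{\hat z_i}\ge\sum_i\langle\varphi_i,\hat z_i\rangle
 =\EE\Big\Vert\sum_i\sigma_i\varphi_i\Big\Vert_*>\frac{\tau k}2 .
\]
So $\norm{\hat z_i}\ge\tau/4$ for at least $\tau k/4$ indices. For these
indices put $x_i=4\hat z_i/\tau$. Omitting terms does not increase a
Rademacher average, so the second alternative follows from (\ref{eq:Kconv}).
\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Choose coordinates as in (\ref{eq:position}). By Sudakov's inequality, for
every $0<r\le1$ there is a finite symmetric set $\Phi\subset K^\circ$ such
that
\begin{equation}\label{eq:net}
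 K^\circ\subset\Phi+rB,\qquad\log\#\Phi\le\frac{C_1\log^2n}{r^2},
\end{equation}
where $C_1\ge1$ is universal. Take
\[
 r=n^{-1/4},\qquad k=\Big\lfloor\frac{\sqrt n}{C_1\log^2n}\Big\rfloor,\qquad
 \tau=\eps^2 .
\]
Then $(\#\Phi)^k\le e^n$, and Theorem~\ref{thm:alt} applies.

If the first alternative holds, Proposition~\ref{prop:conc} gives
\[
 q_{C\eps}(V)\ge\eps^3\sqrt n/8 .
\]
If the second holds, we apply Corollary~\ref{cor:rad} with $\beta=C/\eps^2$ to
$\lceil\eps^2k/4\rceil$ of the vectors, and get
\[
 q_{20\eps}(V)\ge\frac{\eps^2k}4\,(\log n)^{-CA(\eps)} .
\]
For $n\ge n_0(\eps)$, both bounds are at least $\sqrt n/(\log n)^{CA(\eps)}$
with a larger universal $C$. Dividing $\eps$ by a universal constant, we
obtain (\ref{eq:main}).
\qed

\section{Special Classes and Metric Spaces}\label{sec:apps}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
For part 1, choose a basis of $V$ with
$\norm a_\infty\le\norm{\sum a_ix_i}\le D\norm a_\infty$. Apply
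Proposition~\ref{prop:cube} with $N_1(a)=\norm{\sum a_ix_i}$ and $N_2=0$.

For part 2, there is a symmetric set $\Phi\subset K^\circ$ with $\#\Phi\le2m$
and $\norm x\le D\,h_\Phi(x)$ for all $x$. Let $k=\lfloor n/\log(2m)\rfloor$.
We may assume that $k\ge1$, since otherwise the claim is trivial. Rescale the
Euclidean structure so that $\EE\norm G_*=n$, and take $\tau=c_0/(2D)$. Then
$K_\tau\subset(c_0/2)K$, so
\[
 Z\le\mes_n(K_\tau)<c_0^n\,\mes_n(K).
\]
Hence the second alternative of Theorem~\ref{thm:alt} holds. Apply
Corollary~\ref{cor:rad} with $\beta=CD$ to $\lceil\tau k/4\rceil$ of the
vectors.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cotype}]
Assume (\ref{eq:position}), and let $k=\lceil(\log n)^{p+1}\rceil$ and
$\tau=\eps^2$. Define $r$ by $r^2=C_1k\log^2n/n$, so that $r\le1$ for large
$n$, and take $\Phi$ as in (\ref{eq:net}). Then $(\#\Phi)^k\le e^n$.

By the cotype inequality, the second alternative of Theorem~\ref{thm:alt}
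would imply
\[
 \eps^2k/4\le(C\kappa\,\eps^{-2}\log n)^p ,
\]
which is false for large $n$. So the first alternative holds, and
Proposition~\ref{prop:conc} gives
$q_{C\eps}(V)\ge c\,\eps^3n/(\log n)^{p+3}$. The additional logarithm in the
statement absorbs the factor depending on $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Let $\alpha=CA(\eps)$ be the exponent in (\ref{eq:main}), and let
\[
 n=\big\lceil(\log N)^2(\log\log N)^{2\alpha+2}\big\rceil .
\]
For large $N$ we have $\log n\le3\log\log N$. Hence
\[
 \frac{\sqrt n}{(\log n)^\alpha}\ge3^{-\alpha}\log N\,\log\log N>\log N .
\]
Apply Theorem~\ref{thm:main} to any $n$-dimensional subspace of the target.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
Choose $D'>2$ and $0<\eps\le1$ with $(1+\eps)D'\le D$. By \cite{BLMN05}, there
is a subset of at least $N^{c(D')}$ points that is $D'$-bi-Lipschitz
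equivalent to an ultrametric space. That space has at most $N$ points, and it
can be enlarged to an ultrametric space on exactly $N$ points by adding points
at a common large distance. Corollary~\ref{cor:dim} embeds it with distortion
$1+\eps$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM}
N.~Alon and V.~D. Milman.
\newblock Embedding of $\ell_\infty^k$ in finite dimensional Banach spaces.
\newblock {\em Israel J. Math.}, 45:265--280, 1983.

\bibitem{ABV}
J.~Arias-de-Reyna, K.~Ball, and R.~Villa.
\newblock Concentration of the distance in finite dimensional normed spaces.
\newblock {\em Mathematika}, 45:245--252, 1998.

\bibitem{BaL}
D.~Bakry and M.~Ledoux.
\newblock L\'evy--Gromov's isoperimetric inequality for an infinite
dimensional diffusion generator.
\newblock {\em Invent. Math.}, 123:259--281, 1996.

\bibitem{BLMN04}
Y.~Bartal, N.~Linial, M.~Mendel, and A.~Naor.
\newblock Low dimensional embeddings of ultrametrics.
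\newblock {\em European J. Combin.}, 25:87--92, 2004.

\bibitem{BLMN05}
Y.~Bartal, N.~Linial, M.~Mendel, and A.~Naor.
\newblock On metric Ramsey-type phenomena.
\newblock {\em Ann. of Math. (2)}, 162:643--709, 2005.

\bibitem{BM04}
Y.~Bartal and M.~Mendel.
\newblock Dimension reduction for ultrametrics.
\newblock In {\em Proceedings of the 15th ACM--SIAM Symposium on Discrete
Algorithms}, 2004.

\bibitem{BBK}
J.~Bastero, J.~Bernu\'es, and N.~Kalton.
\newblock Embedding $\ell_\infty^n$-cubes in finite dimensional
$1$-subsymmetric spaces.
\newblock {\em Rev. Mat. Univ. Complut. Madrid}, 2, 1989.

\bibitem{BeL}
W.~Bednorz and R.~Lata{\l}a.
\newblock On the boundedness of Bernoulli processes.
\newblock {\em Ann. of Math. (2)}, 180:1167--1203, 2014.

\bibitem{BoL}
S.~G. Bobkov and M.~Ledoux.
\newblock From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev
inequalities.
\newblock {\em Geom. Funct. Anal.}, 10:1028--1052, 2000.

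\bibitem{BM87}
J.~Bourgain and V.~D. Milman.
\newblock New volume ratio properties for convex symmetric bodies in $\RR^n$.
\newblock {\em Invent. Math.}, 88:319--340, 1987.

\bibitem{GM}
M.~Gromov and V.~D. Milman.
\newblock Generalization of the spherical isoperimetric inequality to
uniformly convex Banach spaces.
\newblock {\em Compositio Math.}, 62:263--282, 1987.

\bibitem{J}
R.~C. James.
\newblock Uniformly non-square Banach spaces.
\newblock {\em Ann. of Math. (2)}, 80:542--550, 1964.

\bibitem{LT}
M.~Ledoux and M.~Talagrand.
\newblock {\em Probability in Banach Spaces}.
\newblock Springer, Berlin, 1991.

\bibitem{MS}
E.~Milman and S.~Sodin.
\newblock An isoperimetric inequality for uniformly log-concave measures and
uniformly convex bodies.
\newblock {\em J. Funct. Anal.}, 254:1235--1268, 2008.

\bibitem{OR}
M.~I. Ostrovskii and B.~Randrianantoanina.
\newblock Metric spaces admitting low-distortion embeddings into all
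$n$-dimensional Banach spaces.
\newblock {\em Canad. J. Math.}, 68:876--907, 2016. arXiv:1412.7670.

\bibitem{P81}
G.~Pisier.
\newblock Remarques sur un r\'esultat non publi\'e de B.~Maurey.
\newblock In {\em S\'eminaire d'Analyse Fonctionnelle 1980--1981}, Exp.~V.
\'Ecole Polytechnique, Palaiseau, 1981.

\bibitem{P89}
G.~Pisier.
\newblock {\em The Volume of Convex Bodies and Banach Space Geometry}.
\newblock Cambridge University Press, 1989.

\bibitem{Sa}
N.~Sauer.
\newblock On the density of families of sets.
\newblock {\em J. Combin. Theory Ser. A}, 13:145--147, 1972.

\bibitem{Sh}
S.~Shelah.
\newblock A combinatorial problem; stability and order for models and theories
in infinitary languages.
\newblock {\em Pacific J. Math.}, 41:247--261, 1972.

\end{thebibliography}

\end{document}
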